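\documentclass[12pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The curvature of the Cheng--Yau metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complete K\"ahler--Einstein metric of every bounded pseudoconvex domain in $\bC^2$ with smooth boundary has bounded curvature. No hypothesis of finite type is made. The statement fails for a real algebraic domain in $\bC^n$ for each $n\geq3$, and for some domains in $\bC^2$ with $C^1$ boundary.
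\end{abstract}

\maketitle

By the work of Cheng and Yau \cite{CY80}, completed by Mok and Yau \cite{MY}, every bounded pseudoconvex domain in $\bC^n$ has exactly one complete K\"ahler metric $g$ with $\Ric=-g$. When the boundary is smooth and strictly pseudoconvex, the curvature of $g$ tends at infinity to that of the ball. In particular it is bounded.

For weakly pseudoconvex domains, $g$ is obtained by exhaustion, and the construction gives no control of the curvature near the boundary. Bland treated the strictly pseudoconvex boundary points \cite{Bl83} and the domains $|z|^2+|w|^{2p}<1$ \cite{Bl86}. Yeung \cite{Ye} bounded the curvature under the uniform squeezing condition, which holds for convex domains \cite{KZ}. Points of finite type in $\bC^2$ are accessible through the estimates of Catlin \cite{Ca}. To our knowledge, it was not known whether smoothness of the boundary alone is enough. We show that in dimension two it is.

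\begin{thmA}
The Cheng--Yau metric of a bounded pseudoconvex domain in $\bC^2$ with $C^\infty$ boundary has bounded curvature.
\end{thmA}

The boundary may contain points of infinite type, complex curves or Levi-flat pieces. The proof is local: for any bounded pseudoconvex domain in $\bC^2$, it bounds the curvature near each point around which the boundary is smooth. Neither hypothesis can be dropped.

\begin{thmB}
The holomorphic sectional curvature of the Cheng--Yau metric is unbounded above
\begin{enumerate}
\item on the domain $|z_1z_2|^2+|z_1|^6+|z_2|^6+|z_3|^2+\dots+|z_n|^2<1$ in $\bC^n$, for every $n\geq3$;
\item on some pseudoconvex domains in $\bC^2$ with $C^1$ boundary, arbitrarily $C^1$-close to the ball.
\end{enumerate}
\end{thmB}

The first domain is pseudoconvex, with smooth real algebraic boundary. For $n=3$ it is a bounded version of Herbort's example \cite{He}, whose Bergman kernel grows with a logarithmic factor. Our proof of Theorem A uses only finitely many derivatives of the boundary, but we do not know whether two are enough.

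The proof of Theorem A rests on the $\varepsilon$-regularity theorem of Cheeger and Tian \cite{CT} for Einstein four-manifolds, which requires no lower bound on volume. A \emph{rigid} domain $\re\zeta+\phi(\xi)<0$ can be divided by an arbitrarily short translation, and this makes the local $L^2$ norm of its curvature arbitrarily small. Its curvature is therefore bounded by a universal constant, whatever the subharmonic function $\phi$.

The main task is to compare a general domain with a rigid one on a $g$-ball of fixed radius. Near a point of infinite type, such a ball may be long and may wind around the regions where the Levi form is large. We modify the complex tangent planes so that they become integrable where the Levi form is small. Uniformizing a leaf then gives an analytic disc which follows the ball, and along this disc the domain is almost rigid.

Section \ref{sec:comp} contains the comparison lemmas and the bound for rigid domains. In Section \ref{sec:bdry} we estimate the metric near the boundary, and show that a suitable analytic disc yields a curvature bound. Section \ref{sec:A} constructs these discs and proves Theorem A. Section \ref{sec:B} proves Theorem B.

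\section{Comparison of K\"ahler--Einstein metrics}\label{sec:comp}

All K\"ahler--Einstein metrics are normalized by $\Ric=-g$. We write $\omega$ for the K\"ahler form, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$, and $\bD$ for the unit disc. If $B=B(x,\sigma)$ is a metric ball, $tB$ means $B(x,t\sigma)$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Schwarz lemmas}

\subsubsection{The potential}
Let $\Omega\subset\bC^n$ be pseudoconvex and biholomorphic to a bounded domain. The function $u=\log\det(g_{j\bar k})$ satisfies
\begin{equation}\label{eq:MA}
g_{j\bar k}=u_{j\bar k},\qquad \det(u_{j\bar k})=e^u .
\end{equation}
For a smooth plurisubharmonic function $v$ on $\Omega$,
\begin{equation}\label{eq:max}
\det(v_{j\bar k})\geq e^v\quad\Longrightarrow\quad v\leq u .
\end{equation}
Indeed $\Delta(v-u)\geq n(e^{(v-u)/n}-1)$, and the generalized maximum principle \cite{CY75,MY} applies. In particular $u$ decreases when the domain increases.

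\subsubsection{Local versions}
We need Yau's Schwarz lemma \cite{Ya} on a ball in a possibly incomplete manifold.

\begin{lem}\label{lem:schwarz}
Let $B=B(x,\sigma)$, $\sigma\leq1$, be a relatively compact ball in a K\"ahler--Einstein surface. Let $\Phi$ be a holomorphic map from $B$ to a K\"ahler manifold $(\hat X,\hat g)$, and put $T=\tr_g\Phi^*\hat g$. The following estimates hold on $\frac12B$.
\begin{enumerate}
\item If $\hat X$ is a K\"ahler--Einstein surface, then $\Phi^*\hat\omega^2\leq C\sigma^{-4}\omega^2$.
\item If $|\Rm_{\hat g}|\leq A$ on the image, and some function $\Psi$ on $B$ satisfies $|\Psi|\leq A$ and $\Delta\Psi\geq T-A$, then $T\leq C\sigma^{-2}$.
\item If $\hat X\subsetneq\bC$ is a simply connected domain with its Poincar\'e metric, then $T\leq C\sigma^{-2}$.
\end{enumerate}
The constant depends only on $A$ in (2), and is universal otherwise.
\end{lem}

\begin{proof}
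It suffices to prove the estimates at the center. Suppose that $\Delta v\geq e^v-C$ wherever $v>-\infty$. Let $\rho$ be the distance to $x$, and shrink $\sigma$ slightly. At a maximum of $v+2\log(\sigma^2-\rho^2)$, Laplacian comparison, in the barrier sense, gives $e^v\leq C\sigma^2(\sigma^2-\rho^2)^{-2}$. Hence $e^{v(x)}\leq C\sigma^{-2}$.

For (1), take $v=\frac12\log(\Phi^*\hat\omega^2/\omega^2)$, which satisfies $\Delta v=\frac12T-1\geq e^v-1$. For (2), the Chern--Lu inequality reads $\Delta\log T\geq-1-C_1T$, and we take $v=\log T+(C_1+1)(\Psi-A)$. For (3), compose with a Riemann map sending $\Phi(x)$ to $0$, and apply (2) to the flat metric with $\Psi=|\Phi|^2$.
\end{proof}

\subsubsection{Transfer of a curvature bound}

\begin{lem}\label{lem:transfer}
Let $B$ be as above, and let $\hat g$ be a second K\"ahler--Einstein metric on $B$ with $|\Rm_{\hat g}|\leq A$ and $|\log(\hat\omega^2/\omega^2)|\leq A$. Then $|\Rm_g|\leq C(A,\sigma)$ on $\frac14B$.
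\end{lem}

\begin{proof}
The function $\Psi=\log(\hat\omega^2/\omega^2)$ satisfies $\Delta\Psi=\tr_g\hat g-2$. By Lemma \ref{lem:schwarz}(2), $\hat g\leq Cg$ on $\frac12B$. The volume forms being comparable, the two metrics are uniformly equivalent there.

Each $y\in\frac14B$ is thus the center of a $\hat g$-ball of definite radius, relatively compact in $\frac12B$. Since $\hat g$ is Einstein, the derivatives of its curvature are bounded on a smaller ball. The local construction of \cite[Proposition 1.2]{TY} then gives a locally biholomorphic map from the Euclidean unit ball into this ball, sending $0$ to $y$, under which $\hat g$ is uniformly equivalent to the Euclidean metric. The same is then true of $g$. In these coordinates, $\log\det(g_{j\bar k})$ is a bounded solution of \eqref{eq:MA} whose complex Hessian is bounded above and below. The complex Evans--Krylov estimate \cite[Chapter 2]{Si} and the Schauder estimates bound all its derivatives at $0$.
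\end{proof}

\subsection{Rigid domains}

\begin{thm}[Cheeger and Tian {\cite[Theorem 0.8]{CT}}]
There are $\varepsilon_0,C>0$ with the following property. If $B$ is a relatively compact ball of radius $1$ in an Einstein four-manifold with Einstein constant in $[-3,3]$, and $\int_B|\Rm|^2\leq\varepsilon_0$, then $|\Rm|\leq C$ on $\frac12B$.
\end{thm}

\begin{lem}\label{lem:rigid}
Let $\phi$ be a smooth bounded subharmonic function on a disc. The Cheng--Yau metric of $\hat\Omega=\{(\xi,\zeta):\re\zeta+\phi(\xi)<0\}$ has curvature bounded by a universal constant.
\end{lem}

\begin{proof}
The domain is pseudoconvex and lies in the product of a disc and a half-plane, so the metric exists. By uniqueness it is invariant under imaginary translations of $\zeta$. Fix $x\in\hat\Omega$. The closed unit ball about $x$ has a compact image $S$ under $(\xi,\re\zeta)$. In the complete quotient $\hat\Omega/i\ell\mathbb Z$, the unit ball about $x$ lies in $S\times\mathbb R/\ell\mathbb Z$. The integral of $|\Rm|^2$ over this set is proportional to $\ell$. We take $\ell$ small and apply the theorem.
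\end{proof}

\begin{rem}
Anderson's estimate for stationary vacuum space-times \cite{An} is an earlier instance of a Killing field forcing a universal curvature bound in dimension four.
\end{rem}

\section{The metric near the boundary}\label{sec:bdry}

\subsection{Reduction to a graph}\label{sec:graph}

\subsubsection{Localization}
Let $\Omega_0\subset\bC^2$ be bounded and pseudoconvex, with boundary smooth near the point $0$. Choose affine coordinates $z=x+iy$, $w=s+it$ such that $\Omega_0$ is given near $0$ by $s+F_0(z,t)<0$, where $F_0$ vanishes to second order at $0$. For small $b>0$, set
\[
F=\max(F_0,|z|+|t|-b)\quad\text{if }|z|+|t|<2b,
\]
and $F=|z|+|t|-b$ elsewhere. Define
\[
r=s+F(z,t),\qquad\Omega=\{r<0\}.
\]
The function $F$ is Lipschitz, and $\Omega$ agrees with $\Omega_0$ near $0$. Near each boundary point, $\Omega$ is a convex cone or its intersection with $\Omega_0$, so $\Omega$ is pseudoconvex. It lies in the product of half-planes $\re(w\pm z)<b$.

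From now on $g$ and $u$ refer to $\Omega$. By Lemma \ref{lem:schwarz}(3),
\begin{equation}\label{eq:eucl}
|dz|_g+|dw|_g\leq C\quad\text{on bounded subsets of }\Omega,
\end{equation}
and the same holds for the metric of $\Omega_0$. For either metric, balls of a small fixed radius centered near $0$ therefore stay in the common part of the two domains. Lemma \ref{lem:schwarz}(1), used in both directions, shows that the volume forms are comparable near $0$. By Lemma \ref{lem:transfer}, \emph{it is enough to bound the curvature of $\Omega$ near $0$}.

\subsubsection{Coordinates on the boundary}
For $q\in\Omega$, let $\bar q\in\partial\Omega$ be the point with the same $(z,t)$. Near $0$, the complex tangent planes $H$ of $\partial\Omega$ project isomorphically to the $z$-plane. Straightening the lift of $\partial_x$ to $H$, we obtain coordinates $(x,y,\tau)$ on $\partial\Omega$ in which
\begin{equation}\label{eq:H}
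H=\ker(d\tau-a\,dy),\qquad\lambda:=\partial_xa\geq0 .
\end{equation}
The sign of $\tau$ is chosen so that $\lambda$ is a positive multiple of the Levi form. Fix a small open cube $Q$ centered at $0$, relatively compact in this chart. Since $\lambda$ is smooth and nonnegative near $\overline Q$, the function $\sqrt\lambda$ is Lipschitz on $Q$.

Let $\cU=\{q\in\Omega:\bar q\in\frac12Q,\ |r(q)|<\frac12\}$. By \eqref{eq:eucl} there is $c_0\in(0,1)$ such that $B(p,2c_0)\subset\cU$ for all $p\in\Omega$ close to $0$. A \emph{base point} is a point $q$ with $B(q,c_0)\subset\cU$. For such a point we write
\[
\delta=|r(q)|,\qquad\kappa=\delta^{0.8}.
\]
We always assume $\delta$ sufficiently small. Constants never depend on the base point.

\subsection{First estimates}

The translations which map $\Omega$ into itself control the depth $|r|$ on metric balls.

\begin{lem}\label{lem:depth}
The function $f=\partial_su$ is positive. For every $q\in\Omega$, the Euclidean ball of radius $c/f(q)$ about $q$ lies in $\Omega$, and $|u-u(q)|\leq1$ on it. If $q$ is a base point, then
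\[
f\leq\delta^{-1.01}\quad\text{and}\quad|r|\leq\delta^{0.99}\quad\text{on }B(q,c_0).
\]
\end{lem}

\begin{proof}
For $v$ in an open cone around $-\partial_s$ we have $\Omega+v\subset\Omega$, hence $u(\cdot+v)\leq u$ by \eqref{eq:max}. It follows that $f\geq0$, and that $|\partial_vu|\leq C_1f$ for every real unit vector $v$. Differentiating \eqref{eq:MA} gives $\Delta\partial_vu=\partial_vu$. As $u$ is not constant, the strong maximum principle gives $f>0$.

The gradient estimate \cite{CY75} says that a positive solution of $\Delta h=h$ on $(\Omega,g)$ satisfies $|dh|_g\leq Ch$. We apply it to $f$ and to $2C_1f+\partial_vu$. Since $|\partial_j|_g=|\bar\partial u_j|_g$, we obtain
\begin{equation}\label{eq:grad}
|df|_g\leq Cf,\qquad|v|_g\leq Cf
\end{equation}
for every Euclidean unit vector $v$. Thus $1/f$ has bounded Euclidean gradient. Along a segment of length $c/f(q)$ starting at $q$, the function $f$ stays within a factor $2$ of $f(q)$, and the $g$-length stays bounded. By completeness the segment lies in $\Omega$. Together with $|\partial_vu|\leq C_1f$, this proves the second assertion, and also $f\geq c/|r|$.

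We claim that
\begin{equation}\label{eq:f}
f\leq C|r|^{-1}\log^2|r|\quad\text{on }\cU .
\end{equation}
Let $p=(z,w)\in\cU$ and $m=|r(p)|$. Consider the subharmonic function
\[
\varphi(w')=u(z,w+w')-u(p),\qquad|w'|\leq cm .
\]
Comparison with inscribed balls and with the product of half-planes gives $\varphi\leq C|\log m|$. Moreover $\varphi\leq0$ on a fixed sector around the negative real axis. On the complementary sector $\re\sqrt{w'}\geq c|w'|^{1/2}$, so the maximum principle gives
\[
\varphi(w')\leq C|\log m|\,\re\sqrt{w'/m}
\]
there. On the other hand, $\varphi(c_1/f(p))\geq c_1/2$ for a small fixed $c_1$. This proves \eqref{eq:f}.

By \eqref{eq:grad}, $f$ is comparable to $f(q)$ on $B(q,c_0)$, so $c\delta^{-1}\leq f\leq C\delta^{-1}\log^2\delta$ there. The upper bound is the first estimate. The lower bound and \eqref{eq:f} give the second.
\end{proof}

\begin{lem}\label{lem:horiz}
If $q$ is a base point, then $|\partial r|_g\leq C\delta^{0.49}$ on $B(q,c_0)$.
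\end{lem}

\begin{proof}
Let $p\in B(q,c_0)$ and $m=|r(p)|\leq\delta^{0.99}$. Let $\ell$ be the complex affine function with $\ell(p)=0$ and $d\ell=\partial r(p)$. By \eqref{eq:eucl} and Taylor's formula, the inequality $r<0$ gives $\re\ell<Cm$ on $B(p,\sqrt m)$. Lemma \ref{lem:schwarz}(3) yields $|d\ell|_g(p)\leq C\sqrt m$.
\end{proof}

\subsection{Discs close to the boundary}

\begin{defn}
Let $q$ be a base point and $0<\sigma\leq c_0$. A \emph{$\sigma$-disc at $q$} is a holomorphic map $(\pi,h):\bD\to\bC^2$, with $\pi'$ nowhere zero, such that:
\begin{enumerate}
\item $\pi(0)=z(q)$, $|h(0)-w(q)|\leq C\kappa$, and the image lies within Euclidean distance $C\kappa$ of $Q$;
\item for every path $\gamma$ from $q$ of $g$-length less than $\sigma$, the path $z\circ\gamma$ lifts through $\pi$ to a path in $\bD$ starting at $0$.
\end{enumerate}
\end{defn}

Given such a map $\pi$, we pull back $g$ to
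\[
E=\{(\xi,w)\in\bD\times\bC:(\pi(\xi),w)\in\Omega\},\qquad\tilde q=(0,w(q)).
\]
By (2), the exponential map at $\tilde q$ is defined up to radius $\sigma$. The balls about $\tilde q$ of smaller radius are therefore relatively compact in $E$, and they map onto the corresponding balls about $q$. Lemma \ref{lem:schwarz}(3) gives a universal $\nu\in(0,\frac1{32})$ such that
\begin{equation}\label{eq:nu}
|\xi|<\tfrac12\quad\text{on }B(\tilde q,8\nu\sigma).
\end{equation}
This uses only condition (2).

\subsubsection{Straightening}
Along a complex curve contained in a pseudoconvex boundary, the argument of the normal is harmonic \cite{BF}. The next lemma uses a quantitative form of this fact. Put
\[
\kappa_1=\delta^{0.75},\qquad\eta=\delta^{1.1}.
\]

\begin{lem}\label{lem:straight}
Let $(\pi,h)$ be a $\sigma$-disc. On $|\xi|<\frac12$ there are a holomorphic function $k$ and a smooth subharmonic function $\phi$, with $|k|\leq C$ and $|\phi|\leq C\kappa$, such that the following holds. In the coordinates $(\xi,\zeta)$ defined by $w=h+e^k\zeta$, we have $E=\{R<0\}$, where
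\[
|R-\re\zeta-\phi|<\eta\quad\text{for }|\zeta|\leq\kappa_1 .
\]
\end{lem}

\begin{proof}
We shrink the disc a few times, always keeping its radius above $\frac12$. Let $R$ be $r(\pi,h+\zeta)$ divided by $2|r_w(\pi,h)|$. By the Cauchy estimates, all derivatives of $R$ are uniformly bounded for $|\zeta|\leq c$. We have
\begin{equation}\label{eq:R}
R=\phi_0(\xi)+\re(e^{i\theta(\xi)}\zeta)+O(|\zeta|^2),
\end{equation}
where $\theta$ is real and the remainder vanishes to second order along $\zeta=0$. Since $|\phi_0|\leq C\kappa$, interpolation gives $\|\phi_0\|_{C^2}\leq C\kappa_1$. Pseudoconvexity means that on $R=0$,
\[
\Lambda=R_{\xi\bar\xi}|R_\zeta|^2-2\re(R_{\xi\bar\zeta}R_{\bar\xi}R_\zeta)+R_{\zeta\bar\zeta}|R_\xi|^2\geq0 .
\]

Fix $\xi$ and let $\beta=\pm\sqrt{\kappa_1}$. There is a zero of $R$ with $e^{i\theta}\zeta=i\beta+O(\beta^2)$. At this point
\begin{align*}
R_\xi&=-\beta\theta_\xi+O(\beta^2),&R_{\xi\bar\xi}&=-\beta\theta_{\xi\bar\xi}+O(\beta^2),\\
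R_\zeta&=\tfrac12e^{i\theta}+O(\beta),&R_{\xi\bar\zeta}&=-\tfrac i2\theta_\xi e^{-i\theta}+O(\beta).
\end{align*}
The leading part of $R_{\xi\bar\zeta}R_{\bar\xi}R_\zeta$ is imaginary, so $\Lambda=-\frac14\beta\theta_{\xi\bar\xi}+O(\beta^2)$. Using both signs of $\beta$, we get $|\theta_{\xi\bar\xi}|\leq C\sqrt{\kappa_1}$.

Let $\theta_1$ be the logarithmic potential with the same Laplacian as $\theta$ on the disc. Then $\|\theta_1\|_{C^1}\leq C\sqrt{\kappa_1}$, and $\theta_1-\theta=\im k$ for a holomorphic $k$, uniformly bounded on a smaller disc. Replace $\zeta$ by $e^k\zeta$ and divide $R$ by $|e^k|$. The new function $R$ has the form \eqref{eq:R}, with $\theta_1$ and $\phi_1=|e^{-k}|\phi_0$ in place of $\theta$ and $\phi_0$.

For each $\xi$ it has a zero with $|\zeta|\leq C\kappa$. At this zero,
\[
R_\xi=O(\kappa_1),\qquad R_{\xi\bar\zeta}=O(\kappa_1^{1/2}),\qquad R_{\xi\bar\xi}=(\phi_1)_{\xi\bar\xi}+O(\kappa_1^{3/2}).
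\]
Thus $\Lambda\geq0$ shows that $\phi=\phi_1+C\kappa_1^{3/2}|\xi|^2$ is subharmonic. For $|\zeta|\leq\kappa_1$ we have $|R-\re\zeta-\phi|\leq C\kappa_1^{3/2}=C\delta^{1.125}<\eta$.
\end{proof}

\subsubsection{Comparison with the rigid model}

\begin{lem}\label{lem:disc}
If there is a $\sigma$-disc at $q$, then $|\Rm_g|\leq C(\sigma)$ on $B(q,\nu\sigma)$.
\end{lem}

\begin{proof}
In the coordinates of Lemma \ref{lem:straight}, let
\[
\hat\Omega=\{|\xi|<\tfrac12,\ \re\zeta+\phi<\eta\},
\]
with Cheng--Yau metric $\hat g$ and potential $\hat u$. By Lemma \ref{lem:rigid}, $\hat g$ has universally bounded curvature. In the same coordinates, the potential of $g$ is $U=u+\log|\pi'e^k|^2$. Put $B=B(\tilde q,8\nu\sigma)\subset E$.

Since $|r(\pi,h)|\leq C\kappa$ and $\partial_sr=1$, the function $w-h$ omits a real ray $[C\kappa,\infty)$ on $E$. Its value at $\tilde q$ is $O(\kappa)$. Lemma \ref{lem:schwarz}(3), applied to the slit plane, gives $|w-h|\leq C\kappa$ on $B$. By \eqref{eq:nu} and Lemma \ref{lem:straight}, we have $|\zeta|\leq C\kappa$ on $B$, and $B\subset\hat\Omega$. Lemma \ref{lem:schwarz}(1) now gives
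\[
\hat u\leq U+C\quad\text{on }\tfrac12B .
\]

Conversely, let $X\in B$. Since $\re\zeta\leq C\kappa$ on $\hat\Omega$, Lemma \ref{lem:schwarz}(3) gives $|\zeta|\leq C\kappa$ on the unit $\hat g$-ball about $X$. By Lemma \ref{lem:straight}, the translation $S(\xi,\zeta)=(\xi,\zeta-2\eta)$ maps this ball into $E$. Hence $U(SX)\leq\hat u(X)+C$, again by Lemma \ref{lem:schwarz}(1). The images of $X$ and $SX$ in $\Omega$ are at Euclidean distance at most $C\eta$, and $\eta f\leq\delta^{0.09}$. As $U-u$ depends only on $\xi$, Lemma \ref{lem:depth} gives $|U(SX)-U(X)|\leq1$.

Thus $|U-\hat u|\leq C$ on $\frac12B$, and Lemma \ref{lem:transfer} bounds the curvature on $\frac18B$.
\end{proof}

\section{Bounded curvature}\label{sec:A}

\subsection{Outline of the proof}

The discs are built in two ways, according to the size of the Levi form.

\begin{lem}\label{lem:small}
Let $q$ be a base point and $0<\sigma\leq c_0$. If $\lambda(\bar p)\leq\kappa/4$ for all $p\in B(q,\sigma)$, then there is a $\nu\sigma$-disc at $q$.
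\end{lem}

\begin{lem}\label{lem:large}
Let $q$ be a base point. If $\lambda(\bar q)\geq\delta^{0.82}$, then there is a $c_0$-disc at $q$.
\end{lem}

These lemmas are proved in Sections \ref{sec:small} and \ref{sec:large}.

\begin{proof}[Proof of Theorem A]
Let $q\in\Omega$ be close to $0$. If the hypothesis of Lemma \ref{lem:small} holds with $\sigma=\nu c_0$, then Lemma \ref{lem:disc} bounds the curvature at $q$.

Otherwise some $p\in B(q,\nu c_0)$ has $\lambda(\bar p)>\delta^{0.8}/4$. This $p$ is a base point, and $|r(p)|\leq\delta^{0.99}$ by Lemma \ref{lem:depth}, so $\lambda(\bar p)\geq|r(p)|^{0.82}$. Lemmas \ref{lem:large} and \ref{lem:disc} bound the curvature on $B(p,\nu c_0)$, which contains $q$.

By Section \ref{sec:graph}, the curvature of $\Omega_0$ is bounded near each smooth boundary point. The theorem follows by compactness.
\end{proof}

\subsection{Small Levi form}\label{sec:small}

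We prove Lemma \ref{lem:small}.

\subsubsection{An integrable plane field}
Choose a smooth function $\chi:[0,\infty)\to[0,2\kappa]$ equal to the identity on $[0,\kappa]$. In the notation of \eqref{eq:H}, set
\[
\tilde a(x,y,\tau)=a(x,y,\tau)-\int_0^x\chi\big(\lambda(x',y,\tau)\big)\,dx' .
\]
Then $|\tilde a-a|\leq C\kappa$, and $\partial_x\tilde a=0$ on the open set $O=\{\lambda<\kappa\}\subset Q$. The plane field $\ker(d\tau-\tilde a\,dy)$ is therefore integrable on $O$.

Let $\Sigma$ be the leaf through $\bar q$. The map $z:\Sigma\to\bC$ is a bounded local diffeomorphism, so it makes $\Sigma$ a hyperbolic Riemann surface. Write its universal covering as $(\pi,W):\bD\to\Sigma\subset\bC^2$, with $0$ sent to $\bar q$. The function $\pi$ is holomorphic and $\pi'$ does not vanish.

\subsubsection{Lifting paths}
Let $\gamma$ be a unit speed path from $q$ of length less than $\sigma$, and let $(x,y,\tau)$ be its projection to $\frac12Q$. The coefficients of $\partial r$ do not depend on $s$, and the velocities of $\gamma$ and of its projection differ by $dr(\dot\gamma)\,\partial_s$. Hence \eqref{eq:eucl} and Lemma \ref{lem:horiz} give
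\[
|\dot y|\leq C,\qquad|\dot\tau-a(x,y,\tau)\dot y|\leq C\delta^{0.49}.
\]
Solve $\dot{\tilde\tau}=\tilde a(x,y,\tilde\tau)\dot y$ with $\tilde\tau(0)=\tau(0)$. Gronwall's lemma gives $|\tilde\tau-\tau|\leq C\delta^{0.49}$; it uses only the Lipschitz constant of $a$ and the bound on $\tilde a-a$. The curve $(x,y,\tilde\tau)$ thus stays in $Q$, and along it
\[
\sqrt\lambda\leq\tfrac12\sqrt\kappa+C\delta^{0.49}<\sqrt\kappa=\delta^{0.4}.
\]
So it stays in $O$, hence in $\Sigma$, and it lifts to $\bD$. This is condition (2) with radius $\sigma$. By \eqref{eq:nu}, paths of length less than $\nu\sigma$ lift into $|\xi|<\frac12$.

\subsubsection{Correction of the leaf}
The tangent planes of $\Sigma$ are $C\kappa$-close to the complex lines $H$. Consequently $|\partial W/\partial\bar\xi|\leq C\kappa|\pi'|\leq C\kappa$ on $|\xi|\leq\frac12$. Subtracting the Cauchy transform of $\partial W/\partial\bar\xi$, we obtain a holomorphic function $h$ on $|\xi|<\frac12$ with $|h-W|\leq C\kappa$. The map $\xi\mapsto(\pi(\xi/2),h(\xi/2))$ is a $\nu\sigma$-disc at $q$.\qed

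\subsection{Large Levi form}\label{sec:large}

We prove Lemma \ref{lem:large}. The coordinates and the weight below are in the spirit of \cite{Ca}.

\subsubsection{Polynomial coordinates}
Write $\bar q=(z_0,w_0)$. Since $r_w\neq0$, we can choose inductively the coefficients of a holomorphic polynomial $h_0$ of degree at most $20$, with $h_0(0)=w_0$, so that
\[
r(z_0+z',h_0(z'))=\sum_{j,l\geq1,\ j+l\leq20}a_{jl}\,z'^j\bar z'^l+O(|z'|^{21}).
\]
All coefficients are uniformly bounded. The coefficient $a_{11}$ is the Levi form at $\bar q$, so $a_{11}\geq c\delta^{0.82}$. Define $\rho>0$ by
\[
\sum|a_{jl}|\rho^{j+l}=\delta^{0.92},
\]
and put $\epsilon=\delta^{0.05}$. Then $c\delta^{0.46}\leq\rho\leq C\epsilon$.

The map $\xi\mapsto(z_0+\rho\xi,h_0(\rho\xi))$ satisfies condition (1) of the definition. Introduce
\[
\xi=\frac{z-z_0}{\rho},\qquad\zeta=\frac{2r_w(\bar q)\,(w-h_0(z-z_0))}{\delta^{0.92}},
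\]
and let $V=\{|\xi|<1,\ |\zeta|<1\}$. Condition (2) will follow once we show that $B(q,c_0)\subset V$.

On $|\xi|\leq1$, $|\zeta|\leq2$, Taylor's formula gives
\begin{equation}\label{eq:poly}
\delta^{-0.92}r=\re\zeta+P(\xi)+O_{C^2}(\epsilon).
\end{equation}
Here $P$ is a real polynomial of degree at most $20$ without harmonic terms, and the moduli of its coefficients have sum $1$. The error comes from the remainder $\rho^{21}\delta^{-0.92}$ and from the variation of $r_w$, which is $O(\rho)$. Pseudoconvexity and \eqref{eq:poly} imply $P_{\xi\bar\xi}\geq-C\epsilon$ on $|\xi|\leq1$.

\subsubsection{A small weight}
The polynomial $P_{\xi\bar\xi}$ has degree at most $18$ and norm bounded below. By the Remez inequality \cite{BG}, the subset of the unit disc where $|P_{\xi\bar\xi}|\leq m$ has area at most $Cm^{1/18}$. In particular
\[
S=\{|\xi|\leq1:P_{\xi\bar\xi}\leq\sqrt\epsilon\}
\]
has area at most $C\epsilon^{1/36}$. Choose a smooth function $\chi\geq0$, supported in $|\xi|<2$ and equal to $2$ on $S$, with $\|\chi\|_{L^2}\leq C\epsilon^{1/72}$. Its logarithmic potential $\psi$, normalized by $\psi_{\xi\bar\xi}=\chi$, satisfies $|\psi|\leq C\epsilon^{1/72}$ on the unit disc. Put
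\[
\Psi=\epsilon^{-1/2}(\re\zeta+P)+\psi,\qquad\epsilon_1=\epsilon^{1/144}.
\]
By \eqref{eq:poly} and Lemma \ref{lem:depth}, on $V\cap B(q,c_0)$ we have
\begin{equation}\label{eq:weight}
|\re\zeta+P|\leq C\epsilon,\qquad|\Psi|\leq C\epsilon_1^2,\qquad i\partial\bar\partial\Psi\geq i\,d\xi\wedge d\bar\xi .
\end{equation}

Let $B(p,\sigma)$ be a ball contained in $V\cap B(q,c_0)$. Lemma \ref{lem:schwarz}(2), applied to $\xi/\epsilon_1$ and $\Psi/\epsilon_1^2$, gives $|d\xi|_g\leq C\epsilon_1/\sigma$ on $B(p,\sigma/2)$. On that ball $\xi$, and hence $\re\zeta$ by \eqref{eq:weight}, oscillates by at most $C\epsilon_1$. Lemma \ref{lem:schwarz}(3), applied to a strip, then gives
\begin{equation}\label{eq:slow}
|d\xi|_g(p)+|d\zeta|_g(p)\leq C\epsilon_1/\sigma .
\end{equation}

\subsubsection{Conclusion}
At $q$ we have $\xi=0$ and $|\zeta|\leq C\delta^{0.08}$. Suppose that a nearest point $q^*$ of $\Omega\setminus V$ lies at distance less than $c_0$ from $q$, and join them by a minimizing geodesic. At distance $\sigma$ from $q^*$ on this geodesic, \eqref{eq:slow} applies. Its left side is also at most $C/\delta$, by \eqref{eq:eucl}. The total variation of $(\xi,\zeta)$ along the geodesic is therefore at most
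\[
\int_0^{\delta^2}\frac C\delta\,d\sigma+\int_{\delta^2}^1\frac{C\epsilon_1}\sigma\,d\sigma\leq C\delta+C\epsilon_1|\log\delta|.
\]
This tends to $0$ with $\delta$, contradicting $q^*\notin V$.\qed

\section{Unbounded curvature}\label{sec:B}

\subsection{A model domain}

Both examples come from the domains
\[
D_\varepsilon=\{z\in\bD^n:|z_1z_2|<\varepsilon\},\qquad N=\log(1/\varepsilon).
\]

\begin{lem}\label{lem:model}
Fix $n\geq2$ and $c_1\in(0,1)$. Let $\Omega$ be a pseudoconvex domain with $c_1D_\varepsilon\subset\Omega\subset D_\varepsilon$, where $\varepsilon$ is small. The supremum of the holomorphic sectional curvature of its Cheng--Yau metric is at least $cN/\log N$, with $c=c(n,c_1)>0$.
\end{lem}

\begin{proof}
Put $m=|z_1|^2+|z_2|^2$. The function
\[
v=\frac{|z_1z_2|^2}{\varepsilon^2}+(m+\varepsilon)^{1/N}+\sum_{j\geq3}|z_j|^2
\]
is plurisubharmonic, and bounded on $D_\varepsilon$ independently of $\varepsilon$. In the variables $z_1,z_2$, the complex Hessian of its second term is at least $\mu$ times the identity, where $\mu=cN^{-2}(m+\varepsilon)^{-1}$. Treating the cases $m\leq\varepsilon$ and $m\geq\varepsilon$ separately, we find
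\[
\det(v_{j\bar k})\geq\mu^2+\mu m\varepsilon^{-2}\geq cN^{-4}\varepsilon^{-2}.
\]
Applying \eqref{eq:max} to $v$ plus a constant, we get
\begin{equation}\label{eq:low}
u(0)\geq2N-4\log N-C .
\end{equation}
The domain $\Omega$ contains the polydiscs of radii $c_1(1,\varepsilon,1,\dots,1)$ and $c_1(\varepsilon,1,1,\dots,1)$. Hence $u\leq2N+C$ on the disc of radius $c_1/2$ in each coordinate axis, and so $u-u(0)\leq C\log N$ there.

Let $K\geq1$ be an upper bound for the holomorphic sectional curvature. The metric induced on the $j$-th axis has density $\varphi=u_{j\bar j}$ and Gauss curvature at most $K$. Thus $\varphi_{j\bar j}\geq-CK\varphi^2$. For such a function, the mean value inequality \cite[\S4.3]{MS} states that
\[
\int_{|z_j|<\rho}\varphi\leq\frac cK\quad\Longrightarrow\quad\varphi(0)\leq\frac C{\rho^2}\int_{|z_j|<\rho}\varphi .
\]
By Jensen's formula, this integral is at most $C\log N/\log(c_1/(2\rho))$. We may therefore take $\rho=N^{-CK}$, which gives $u_{j\bar j}(0)\leq N^{CK}$. By \eqref{eq:MA} and Hadamard's inequality, $u(0)\leq CK\log N$. Comparison with \eqref{eq:low} proves the lemma.
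\end{proof}

\subsection{The algebraic example}

Let $\Omega$ be the domain of Theorem B(1). For small $\delta>0$, put $A=1-(1-\delta)z_n$. On $|z_n|<1$ we have $\re A\geq\delta$ and $1-|z_n|^2\leq2|A|$. Define an injective holomorphic map $G$ by
\begin{gather*}
G_j=\frac{\delta^{1/12}z_j}{2A^{1/4}}\quad(j=1,2),\qquad G_j=\frac{z_j}{2A^{1/2}}\quad(2<j<n),\\
G_n=\frac{z_n-1+\delta}A .
\end{gather*}
On $\Omega$, each of $|z_1|^6$, $|z_2|^6$, $|z_1z_2|^2$ and $|z_j|^2$ (for $2<j<n$) is less than $2|A|$. Hence $G(\Omega)\subset D_\varepsilon$ with $\varepsilon=\delta^{1/6}$.

Where $|G_n|<\frac12$, both $|A|$ and $1-|z_n|^2$ are comparable to $\delta$. The preimage of a point of $c_1D_\varepsilon$ thus satisfies
\[
|z_1|,|z_2|\leq Cc_1\delta^{1/6},\qquad|z_1z_2|\leq Cc_1^2\delta^{1/2},\qquad|z_j|\leq Cc_1\delta^{1/2}\quad(2<j<n).
\]
It lies in $\Omega$ if $c_1$ is small, independently of $\delta$. We apply Lemma \ref{lem:model} to $G(\Omega)$ and let $\delta\to0$.\qed

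\subsection{Perturbations of the ball}

Let $\mathbb B\subset\bC^2$ be the closed ball of radius $2$. We consider functions $r$ on $\mathbb B$ which are $C^1$-close to $|z|^2+|w|^2-1$. We say that $r$ has property $(P_\varepsilon)$ if some injective holomorphic map $G$ sends a neighborhood of $\{r\leq0\}$ into $D_\varepsilon$, and $G(\{r<0\})$ contains the closure of $\frac1{10}D_\varepsilon$. This property is open for the uniform topology.

\begin{lem}\label{lem:dense}
Let $r$ be smooth and strictly plurisubharmonic, and let $0<\varepsilon<1$. Then $r$ is a $C^1$ limit of smooth strictly plurisubharmonic functions with property $(P_\varepsilon)$.
\end{lem}

\begin{proof}
Take a point of $\{r\leq0\}$ farthest from the center of $\mathbb B$. Choose affine coordinates centered there, so that $r=\re w+O(|z|^2+|w|^2)$ and $\{r\leq0\}$ lies in a ball tangent to $\re w=0$ at the origin. For large $L$, put $\alpha=e^{-8L}$ and
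\[
\psi=\frac\alpha2\log\frac{|z|^2+\alpha^{3/2}}{\alpha^{5/4}}+\frac\alpha2\log\Big(\frac{|w|^2}{\alpha^2L^2}+\varepsilon^2\Big).
\]
(Small, nearly singular logarithmic terms in $z$ also appear in the study of the Kobayashi metric by Forn\ae ss and Lee \cite{FL}.) The function $\psi$ is plurisubharmonic. On $\mathbb B$ we have
\[
|\psi|\leq C_1\alpha L,\qquad|d\psi|\leq\alpha^{1/4}+(\varepsilon L)^{-1},
\]
so $\psi\to0$ in $C^1$ as $L\to\infty$.

In the global coordinates $X=\varepsilon\alpha^{-5/8}ze^{w/\alpha}$, $Y=w/(\alpha L)$, we have
\begin{equation}\label{eq:exp}
e^{2(\re w+\psi)/\alpha}=\Big(\frac{|X|^2}{\varepsilon^2}+e^{2L(\re Y-1)}\Big)\big(|Y|^2+\varepsilon^2\big).
\end{equation}

We claim that $\re w+\psi\leq o(\alpha)$ on $\{r+\psi\leq0\}$. This is clear where $\re w\leq-C_1\alpha L$. Any other point of this set lies within $C\alpha L$ of the tangent ball, so it satisfies $|\re w|\leq C\alpha L$ and $|z|,|w|\leq C\sqrt{\alpha L}$. Since $r\geq0$ on $\re w=0$, we have $r\geq\re w-C(\alpha L)^{3/2}$ at that point, which proves the claim. By \eqref{eq:exp}, for large $L$,
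\[
|X|\leq\sqrt2,\qquad|XY|\leq\sqrt2\,\varepsilon,\qquad\re Y<2\qquad\text{on }\{r+\psi\leq0\}.
\]

Conversely, suppose that $|X|,|Y|\leq\frac12$ and $|XY|\leq\varepsilon/2$. Then \eqref{eq:exp} is at most $\frac12+o(1)$. Moreover $|w|\leq\alpha L$ and $|z|\leq\alpha^{9/16}/\varepsilon$, so $r=\re w+o(\alpha)$. Hence $r+\psi<0$ at such a point.

These two inclusions show that $r+\psi$ has property $(P_\varepsilon)$, with the map $G=(X/2,\ Y/(4-Y))$.
\end{proof}

\begin{proof}[Proof of Theorem B(2)]
Start from $r_0=|z|^2+|w|^2-1$. By Lemma \ref{lem:dense}, choose successively functions $r_j$ with property $(P_{2^{-j}})$. Since each of these properties is open, we can take the differences $r_{j+1}-r_j$ so small in $C^1$ that the limit $r$ has all of them. This limit is $C^1$, plurisubharmonic, and as close to $r_0$ as we wish. The domain $\{r<0\}$ is pseudoconvex with $C^1$ boundary, and Lemma \ref{lem:model} shows that its holomorphic sectional curvature is unbounded above.
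\end{proof}

\begin{rem}
The domains $\{r_j<0\}$ are smooth and strictly pseudoconvex. So the curvature bound of Cheng and Yau is not uniform on any $C^1$-neighborhood of the ball.
\end{rem}

\end{document}
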